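# Determinacy and generic absoluteness for the Chang model over the universally Baire sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that κ is supercompact and that there is a proper class of Woodin cardinals. We consider the inner model built from all countable sequences of ordinals, all universally Baire sets and all club filters. We prove the conjecture of Müller and Sargsyan that this model satisfies $\mathsf{AD}^+$ after forcing with $\mathrm{Col}(\omega,{<}\kappa)$. Moreover, its sets of reals are exactly the universally Baire sets, and its club filters are ultrafilters. Once $2^\kappa$ has been made countable, its theory cannot be changed by set forcing.

## 1. Introduction

Let $\mathbb R=\omega^\omega$, let $\Gamma^\infty$ be the set of universally Baire (uB) sets of reals, and let $\mu_\alpha$ be the club filter on $\mathcal P_{\omega_1}(\alpha)$. Müller and Sargsyan [MS, §1] proposed
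$$\mathsf C=L(\mathrm{Ord}^\omega,\Gamma^\infty,\mathbb R)[\langle\mu_\alpha:\alpha\in\mathrm{Ord}\rangle]$$
as a candidate model of determinacy over which to force strong forcing axioms. They made the following conjecture.

**Conjecture (Müller–Sargsyan).** Suppose κ is supercompact, there is a proper class of Woodin cardinals, and $G\subseteq\mathrm{Col}(\omega,{<}\kappa)$ is generic. Then $\mathsf C\models\mathsf{AD}^+$ in $V[G]$.

The stated goal of their program is to show that the theory of $\mathsf C$ cannot be changed by forcing. We settle both problems, the second after a preliminary collapse as in Woodin's Sealing Theorem.

### Previous results

- Woodin's Sealing Theorem gives $\mathsf{AD}^+$ and generic absoluteness for $L(\Gamma^\infty,\mathbb R)$ after a supercompact cardinal is collapsed, assuming a proper class of Woodin cardinals [L1, §3.4].
- From a proper class of Woodin limits of Woodin cardinals, Woodin proved generic absoluteness for $L(\mathrm{Ord}^\omega)$ [L1, Ch. 3]. From the same hypothesis he proved that its extension by club filters satisfies $\mathsf{AD}^+$ and "$\omega_1$ is supercompact" ([W]; see [GMS, §1]). These models are not constructed over $\Gamma^\infty$.
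- Sargsyan [Sa] proved $\mathsf{AD}^+$ for a Chang model over the derived model of a hod mouse. Gappo, Müller and Sargsyan [GMS], and independently Steel, added club filters. These constructions require a hod mouse and add countable sequences only below a fixed ordinal. See [GS] and [BLS] for applications.
- Müller and Sargsyan [MS] proved Sealing for $L(\Gamma^\infty,\mathbb R)$ extended by one club filter, the one on $\mathcal P_{\omega_1}(\Gamma^\infty)$. They used a strengthening of a huge cardinal. They also proved a weak form of Sealing for the model constructed over a definable power set of $\Gamma^\infty$.

### The theorem

We treat a model containing $\mathsf C$. For $Y\ne\emptyset$, a *club* in $\mathcal P_{\omega_1}(Y)$ is the set of countable closure points of some $F:Y^{<\omega}\to Y$. Write $\mu(Y,S)$ if $S\subseteq\mathcal P_{\omega_1}(Y)$ contains a club. Put
$$W_0=V_{\omega+1}\cup\Gamma^\infty,\qquad W_{\alpha+1}=\mathrm{Def}(W_\alpha,\in,\mu)\cup\mathcal P_{\omega_1}(W_\alpha),$$
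and take unions at limits. Let $W=\bigcup_\alpha W_\alpha$ and $\mathbf W=(W,\in,\mu,\Gamma^\infty)$. As usual, $\mathbf W$ satisfies ZF in the expanded language. It is closed under ω-sequences, so it satisfies DC.

**Theorem.** Suppose κ is supercompact and there is a proper class of Woodin cardinals. Let $V'$ be a $\mathrm{Col}(\omega,{<}\kappa)$-extension of $V$, or any set-generic extension in which $(2^\kappa)^V$ is countable. Then in $V'$:

**(a)** $\mathcal P(\mathbb R)\cap W=\Gamma^\infty$.

**(b)** If $Y,S\in W$, $Y\neq\emptyset$ and $S\subseteq\mathcal P_{\omega_1}(Y)$, then $S$ contains or is disjoint from a club.

Furthermore:

**(c)** All these structures $\mathbf W^{V'}$ are elementarily equivalent.

**(d)** Suppose $(2^\kappa)^V$ is countable in $V[h]$, and $V[h][h']$ is a further set-generic extension. For every formula φ and finite tuple $\vec A$ of uB sets of $V[h]$,
$$\mathbf W^{V[h]}\models\varphi(\vec A)\iff\mathbf W^{V[h][h']}\models\varphi(\vec A^{h'}),$$
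where $\vec A^{h'}$ consists of the canonical extensions.

Elementary equivalence of proper classes is understood as a scheme. Real parameters are covered by (d), via singletons.

**Corollary.** In each such $V'$, both $W$ and $\mathsf C$ satisfy $\mathsf{AD}^++\mathsf{AD}_{\mathbb R}$, and $W$ satisfies "$\omega_1$ is supercompact". Clauses (a), (c) and (d) also hold for $\mathsf C$. In particular, the Müller–Sargsyan conjecture is true.

*Proof.* The model $\mathsf C$ is a uniformly definable inner model of $\mathbf W$ containing $\Gamma^\infty$, so (a), (c) and (d) pass to it. This remains true if $\mu_\alpha$ is taken on $\mathcal P_{\omega_1}(\alpha^\omega)$.

With a proper class of Woodin cardinals, every uB set $A$ satisfies $L(A,\mathbb R)\models\mathsf{AD}^+$ (Woodin) and has a uB scale (Steel). Since $\mathsf{AD}^+$ holds whenever it holds in every $L(A,\mathbb R)$, clause (a) shows that both models satisfy $\mathsf{AD}^+$ and "every set of reals is Suslin". This implies $\mathsf{AD}_{\mathbb R}$ (Martin, Woodin). See [St] and [L2] for these facts. By (b), $\{S\in W:\mu(Y,S)\}$ is a normal, fine, countably complete ultrafilter in $W$. ∎

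We do not construct elementary embeddings between the structures in (d), and we do not address the regularity of Θ in $W$.

### Method

Our argument has parallels with that of [Sa]. There one first shows that the Chang model over a derived model is unchanged when the derived model is presented in another way. One then absorbs the countable parameter defining a set of reals at a bounded stage. The definition becomes a term that all later models interpret correctly, and so the set is universally Baire.

Sargsyan uses genericity iterations of a hod mouse. We have no iteration strategy, so we use the stationary tower for the invariance (Lemma 7) and elementary hulls for the term argument (Lemma 9). The same invariance gives (b), through Lemma 8.

The comparison of the tower with the Lévy collapse, and the use of trees of hulls, go back to Woodin [L1, Ch. 3] and [FMW]. Applying the tower to a least failure of the club dichotomy is also the strategy of [KMV]. Lemmas 10 and 12 are a version of the main step of Woodin's Sealing Theorem, proved here in the form we need.

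## 2. Preliminaries

Call a class *measured* if (b) holds for all $Y,S$ in it.

**Lemma 1.** Let $M\subseteq M'$ be transitive models of ZFC with the same ω-sequences of ordinals and the same $\Gamma^\infty$. If $M$ satisfies "$W_\beta$ is measured for all $\beta<\alpha$", then $W_\alpha^M=W_\alpha^{M'}$. If $M$ satisfies "$W$ is measured", then $\mathbf W^M=\mathbf W^{M'}$.

*Proof.* Clubs of $M$ are clubs of $M'$, so the two models agree about μ on each measured level. Now use induction. ∎

For infinite γ, a *γ-code on $I$* is a pair $t=(T,T')$ of trees on some $I\times J$ such that $\mathrm{Col}(\omega,\gamma)$ forces $p[T]=I^\omega\setminus p[T']$. In any extension by a poset of size at most γ, the projections are complementary and $t$ is still a γ-code. A set of reals is *γ-uB* if it is $p[T]$ for a γ-code on ω. It is uB if it is γ-uB for all γ. Its canonical extensions are the projections of these trees in generic extensions.

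For $c:\omega^{<\omega}\to I$ put
$$A(t,c)=\{x\in\mathbb R:\langle c(x{\restriction}n):n<\omega\rangle\in p[T]\}.$$
Pulling the trees back along $c$ gives a γ-code on ω for $A(t,c)$.

Let $i:V\to M$ be elementary, with $M$ transitive. Then $i$ maps branches to branches, and $p[i(T)]\cap p[i(T')]=\emptyset$ is absolute. Hence, in any outer model where $p[T]\cup p[T']=I^\omega$,
$$A(t,c)=A(i(t),i\circ c).\tag{1}$$
Likewise $p[T]=p[i(T)]$ there if $I=\omega$.

**Lemma 2.** Assume a proper class of Woodin cardinals, and let $|\mathbb P|\le\gamma$. There is a γ-code $t\in V$ such that $\mathbb P$ forces every uB set to be of the form $A(t,c)$.

*Proof.* This is the Martin–Solovay construction. Let $\rho=2^{2^{|\gamma|}}$. By theorems of Martin–Steel and Woodin [L1, §3.3], every uB set $A$ of $V^{\mathbb P}$ is $\rho^+$-homogeneously Suslin. That is, there are $\rho^+$-complete ultrafilters $c(s)$ on $\lambda^{|s|}$, forming a tower along each real, such that $x\in A$ iff the tower along $x$ is countably complete.

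By Lévy–Solovay, these ultrafilters are generated by ultrafilters of $V$, with which we identify them. There are at most ρ nice names for sets of reals. So we can fix one $\lambda>\rho$ and a set $I\in V$ of at most ρ such ultrafilters containing all that are needed.

In an extension by a poset of size at most γ, a tower $\langle u_n\rangle\in I^\omega$ is countably incomplete iff there are $f_n:\lambda^n\to\lambda^+$ such that $f_{n+1}(s)<f_n(s{\restriction}n)$ for $u_{n+1}$-almost all $s$. Each $f_n$ can be taken in $V$. This gives a tree $T'\in V$ projecting to the sequences that are not countably complete towers.

There are at most ρ nice $\mathrm{Col}(\omega,\gamma)$-names for elements of $I^\omega$. For each, choose a name for a sequence of ground-model measure-one sets that witnesses incompleteness whenever the named sequence is an incomplete tower. At most ρ sets are possible values of terms of these sequences. For $u\in I$, let $B_u\in u$ be contained in every such set that belongs to $u$. Let $T$ search for a tower $\langle u_n\rangle$ and a $z\in\lambda^\omega$ with $z{\restriction}n\in B_{u_n}$ for all $n$. Then $p[T]$ is forced to be the set of countably complete towers, and $t=(T,T')$ works. ∎

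**Corollary 3.** Assume a proper class of Woodin cardinals. Two set-generic extensions of $V$ with the same ω-sequences of ordinals have the same uB sets.

*Proof.* In either extension, a set is uB iff for all large γ it equals $A(t,c)$ for some γ-code $t\in V$ and some $c$. The two extensions contain the same maps $c$. ∎

**Lemma 4.** Suppose δ is supercompact and $(T,T')$ is a γ-code on ω for every infinite $\gamma<\delta$. In any set-generic extension where $p[T]\cup p[T']=\mathbb R$, the set $p[T]$ is uB.

*Proof.* Let γ exceed the size of the forcing. Take $i:V\to M$ with critical point δ, $i(\delta)>\gamma$ and $V_{\gamma+\omega}\subseteq M$. Then $(i(T),i(T'))$ is a γ-code in $M$. It is also one in $V$, since $M$ has all nice $\mathrm{Col}(\omega,\gamma)$-names for reals. In the extension, $p[T]=p[i(T)]$. ∎

## 3. Invariance of the model

In Sections 3–5, δ is supercompact and there is a proper class of Woodin cardinals. Thus δ is Woodin, and both the Woodin cardinals and the measurable cardinals are stationary in δ. In Sections 3 and 4, θ is a sufficiently large regular cardinal.

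Let $\mathbb Q=\mathbb Q_{<\delta}$ be the countable stationary tower. Its conditions are the $a\in V_\delta$ that are stationary in $\mathcal P_{\omega_1}(\cup a)$. We have $b\le a$ iff $\cup b\supseteq\cup a$ and $X\cap\cup a\in a$ for all $X\in b$.

A set $X$ *captures* $D\subseteq\mathbb Q$ if $X\cap\cup d\in d$ for some $d\in X\cap D$. A set $X'\supseteq X$ *end-extends $X$ below γ* if $X'\cap V_\beta=X\cap V_\beta$ for all $\beta\in X\cap\gamma$. For inaccessible γ, a set $D\subseteq\mathbb Q_{<\gamma}$ is *semiproper at γ* if club many countable $X\prec V_{\gamma+1}$ have a countable end-extension $Y\prec V_{\gamma+1}$ below γ that captures $D$.

We use two theorems of Woodin [L1, §§2.5, 2.7].

**(T1)** A generic $K\subseteq\mathbb Q$ gives an elementary $j:V\to M$, where $M$ is transitive and closed under ω-sequences in $V[K]$, and $j(\omega_1)=\delta=\omega_1^{V[K]}$. For $a\in\mathbb Q$, we have $a\in K$ iff $j[\cup a]\in j(a)$. Every element of $M$ is $j(f)(j[\cup a])$ for some $a\in K$ and some function $f\in V$ on $a$.

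**(T2)** If ξ is Woodin and $D\subseteq\mathbb Q_{<\xi}$ is dense, then $D\cap V_\gamma$ is semiproper at γ for unboundedly many inaccessible $\gamma<\xi$.

Suppose $D$ is semiproper at γ, and $X\prec H_\theta$ is countable with $\gamma,D\in X$. Then $X$ has a countable end-extension $X'\prec H_\theta$ below γ that captures $D$. To see this, take $Y$ as above for $X\cap V_{\gamma+1}$, and put $X'=\{f(y):f\in X,\ y\in Y\cap V_\gamma\}$. Then $X'\cap V_\gamma=Y\cap V_\gamma$.

Fix $K$, $j$ and $M$ as in (T1). For limit $\xi<\delta$, let $\mathcal D_\xi\in V$ consist of all $D\subseteq\mathbb Q\cap V_\xi$ such that $D\cap V_\gamma$ is semiproper at γ for unboundedly many inaccessible $\gamma<\xi$. Put
$$E=\{\xi<\delta:\xi\text{ is a limit and }K\text{ meets every member of }\mathcal D_\xi\}.$$

**Lemma 5.**

1. Suppose $Z\prec H_\theta^V$, $\delta\in Z$ and $Z\cap\delta=\xi\in E$, where $Z\in V[K]$ need not belong to $V$. Then $K\cap V_\xi$ meets every dense subset of $\mathbb Q$ in $Z$. Also $Z[K]\prec H_\theta^{V[K]}$ and $Z[K]\cap\mathrm{Ord}=Z\cap\mathrm{Ord}$.
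2. If $B\subseteq\delta$ is stationary in $V$, then $B\cap E$ is stationary in $V[K]$.
3. If moreover $B$ consists of measurable cardinals and $S_0\subseteq\omega_1$ is stationary in $V$, then $B\cap j(S_0)$ is stationary in $V[K]$.

*Proof.* (1) Since δ is inaccessible, $V_\xi\subseteq Z$. If $D\in Z$ is dense, then $D\cap V_\xi\in\mathcal D_\xi$ by (T2) and elementarity. So $K$ is generic over $Z$, and the conclusions follow.

(2) Work in $V$. Fix a condition $a$ and a name $\dot C$ for a club in δ. Choose $Z\prec H_\theta$ containing $\delta,a,\dot C$ with $\xi=Z\cap\delta\in B$. Then $a\in V_\xi$. Call $X$ *full* if it captures every member of $X\cap\mathcal D_\xi$.

*Claim.* If $X\prec H_\theta$ is countable, $\xi\in X$ and $\beta\in X\cap\xi$, then there is a full countable $X'\prec H_\theta$ with $X\subseteq X'$ and $X'\cap V_\beta=X\cap V_\beta$.

To prove this, build $X=X_0\subseteq X_1\subseteq\cdots$ and $\beta<\gamma_0<\gamma_1<\cdots$. At step $n$, bookkeeping provides some $D\in X_n\cap\mathcal D_\xi$. Choose $\gamma_n\in X_n\cap\xi$ at which $D\cap V_{\gamma_n}$ is semiproper. Let $X_{n+1}$ end-extend $X_n$ below $\gamma_n$ and capture $D\cap V_{\gamma_n}$. Later steps add nothing to $V_{\gamma_n}$, so $D$ stays captured. The union proves the Claim.

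Applied with $\beta=\mathrm{rank}(a)$ to models containing $a$ and a given function on $V_{\xi+1}$, the Claim shows that
$$b=\{X\in\mathcal P_{\omega_1}(V_{\xi+1}):X\text{ is full and }X\cap\cup a\in a\}$$
is stationary. So $b\le a$. Suppose $b\in K$ and $D\in\mathcal D_\xi$. Then $j[V_{\xi+1}]$ captures $j(D)$, so $j[\cup d]\in j(d)$ for some $d\in D$. Thus $d\in K$. Hence $b$ forces $\xi\in E$, and by (1) it forces $\xi\in\dot C$.

(3) Now ξ is measurable. It suffices to show that
$$b'=\{X\in b:\mathrm{otp}(X\cap\xi)\in S_0\}$$
is stationary, since $b'$ then forces $\xi\in\dot C\cap j(S_0)$.

Given $F:V_{\xi+1}^{<\omega}\to V_{\xi+1}$, take a full countable $X_0\prec H_\theta$ with $F,a,\xi\in X_0$ and $X_0\cap\cup a\in a$. Let $U\in X_0$ be a normal measure on ξ. We build a continuous chain $\langle X_\alpha:\alpha<\omega_1\rangle$.

Given $X_\alpha$, choose $\beta\in\bigcap(U\cap X_\alpha)$. By normality, $X^+=\{f(\beta):f\in X_\alpha\}\prec H_\theta$ satisfies $X^+\cap V_\beta=X_\alpha\cap V_\xi$. Apply the Claim to $X^+$ and β to obtain $X_{\alpha+1}$.

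These are end-extensions below ξ. So unions at limits are full, and $X_\alpha\cap\cup a$ is constant. The ordinals $\mathrm{otp}(X_\alpha\cap\xi)$ form a club in $\omega_1$, so one of them lies in $S_0$. The corresponding $X_\alpha\cap V_{\xi+1}$ belongs to $b'$ and is closed under $F$. ∎

A *small extension* is a model $V[h]\subseteq V[K]$ with $h$ generic for a poset in $V_\delta$. Since $\delta=\omega_1^{V[K]}$ is inaccessible in $V[h]$, the model $V[K]$ contains $V[h]$-generics through every condition of every poset of size less than δ in $V[h]$.

**Lemma 6.** Every ω-sequence of ordinals in $V[K]$ belongs to a small extension. In $V[K]$ there is a proper forcing that adds no ω-sequences of ordinals and adds a $V$-generic $G\subseteq\mathrm{Col}(\omega,{<}\delta)$ with
$$\mathrm{Ord}^\omega\cap V[G]=\mathrm{Ord}^\omega\cap V[K].$$

*Proof.* Let $\dot s$ name an ω-sequence of ordinals. By Lemma 5(2), there is $Z\prec H_\theta^V$ containing δ and $\dot s$ such that $\xi=Z\cap\delta$ is a Woodin cardinal in $E$. By (T2), $K\cap V_\xi$ is generic for $\mathbb Q_{<\xi}$. By Lemma 5(1), it decides every value of $\dot s$. So $\dot s^K\in V[K\cap V_\xi]$.

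In $V[K]$, let $\mathbb S$ consist of the $V$-generic filters on the posets $\mathrm{Col}(\omega,{<}\beta)$, $\beta<\delta$, ordered by extension. Any $g\in\mathbb S$ and any ω-sequence $s$ of ordinals lie in a common small extension. By universality of the collapse, $g$ extends to arbitrarily long $g'\in\mathbb S$ with $s\in V[g']$. So the union $G$ of an $\mathbb S$-generic is $V$-generic, by the δ-chain condition, and $V[G]$ contains every such $s$.

Let $\sigma\prec H_\theta^{V[K]}$ be countable with $\mathbb S\in\sigma$. Let $\xi=\sigma\cap\delta$ and $g_0\in\mathbb S\cap\sigma$. Build an increasing sequence of $g_n\in\mathbb S\cap\sigma$ such that:

- every dense subset of $\mathbb S$ in σ contains some $g_n$;
- each of the countably many dense $D\subseteq\mathrm{Col}(\omega,{<}\xi)$ in $V$ is met by some $g_n$.

For the second requirement, suppose $g_n$ is generic on $\mathrm{Col}(\omega,{<}\beta)$. Genericity gives $p\in D$ with $p{\restriction}\beta\in g_n$. Since $p\in\sigma$, some extension of $g_n$ in σ contains $p$.

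Now $\bigcup_n g_n$ is a condition below a σ-generic sequence. Hence $\mathbb S$ is proper and adds no ω-sequences of ordinals. ∎

Fix such a $G$. Let $\mathbb R^*$ be the common set of reals of $V[K]$ and $V[G]$. Put
$$\mathbb R_\xi=\bigcup_{\beta<\xi}\mathbb R^{V[G\restriction\beta]},\qquad V(\mathbb R^*)=\bigcup_\alpha L(V_\alpha\cup\mathbb R^*).$$
Then $V(\mathbb R^*)$ is an inner model of both $V[K]$ and $V[G]$. We use three consequences of the factorization and homogeneity of the Lévy collapse [So].

**(S1)** In $V(\mathbb R^*)$, every set is definable from a real and an element of $V$, and every nonempty set is a surjective image of some $\lambda\times\mathbb R^*$. This model is closed under ω-sequences in $V[G]$. It contains each of its subsets that is definable in $V[G]$ from parameters in $V(\mathbb R^*)$.

**(S2)** Given a formula φ, a set $v\in V$ and an infinite cardinal $\gamma<\delta$, there is a $\mathrm{Col}(\omega,\gamma)$-name $\tau_\gamma\in H_{(2^\gamma)^+}$, independent of $G$, such that
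$$\tau_\gamma^h=\{(x,r)\in\mathbb R^2\cap V[h]:V(\mathbb R^*)\models\varphi(x,r,v)\}$$
for every $V$-generic $h\subseteq\mathrm{Col}(\omega,\gamma)$ in $V[G]$.

**(S3)** Suppose $B\subseteq\delta$ is stationary in $V[G]$ and definable there from $\langle\mathbb R_\xi:\xi<\delta\rangle$ and parameters in $V(\mathbb R^*)$. Then $B$ has a stationary subset in $V$.

For (S3), the parameters are definable from elements of some $V[G{\restriction}\beta]$. Coordinatewise automorphisms of the tail forcing preserve every $\mathbb R_\xi$. So membership in $B$ is decided by conditions in $G{\restriction}\beta$, and $B$ is a countable union of sets from $V$.

**Lemma 7 (invariance).** If $Y,S\in V(\mathbb R^*)$ and $S\subseteq\mathcal P_{\omega_1}(Y)$, then $S$ is stationary in $V[K]$ iff it is stationary in $V[G]$. Consequently
$$\mathbf W^{V[K]}=\mathbf W^{V[G]}\quad\text{and}\quad W^{V[K]}\subseteq V(\mathbb R^*).$$

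*Proof.* If $S$ is stationary in $V[K]$, then by properness it is stationary in $V[K][G]$, and hence in $V[G]$.

Conversely, suppose $S$ is stationary in $V[G]$. Let $F:Y^{<\omega}\to Y$ be in $V[K]$. Fix surjections $\Phi:\lambda\times\mathbb R^*\to Y$ in $V(\mathbb R^*)$ and $e:\delta\to\mathbb R^*$ in $V[K]$. Fix $\mathbb Q$-names $\dot F,\dot\Phi,\dot e$ for these objects.

In $V[G]$, let $B$ be the set of $\xi<\delta$ for which there is a countable $Z\prec H_\theta^V$ containing $\delta,\lambda,\dot F,\dot\Phi,\dot e$ such that
$$Z\cap\delta=\xi\quad\text{and}\quad\Phi[(Z\cap\lambda)\times\mathbb R_\xi]\in S.$$
This set is stationary. Indeed, take a countable elementary submodel σ of a large initial segment of $V[G]$ that contains the relevant objects and a given club, with $\sigma\cap Y\in S$. Then $\sigma\cap\mathbb R^*=\mathbb R_{\sigma\cap\delta}$, so $Z=\sigma\cap H_\theta^V$ witnesses $\sigma\cap\delta\in B$.

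By (S3), $B$ has a stationary subset $B_0\in V$. By Lemma 5(2) and properness, $B_0\cap E$ is stationary in $V[K][G]$. So there is $\xi\in B_0\cap E$ with $e[\xi]=\mathbb R_\xi$. Let $Z$ witness $\xi\in B$.

Since $Z$ is countable, $Z\in V[K]$. By Lemma 5(1), $Z[K]$ is elementary and has the same ordinals as $Z$. Hence $Z[K]\cap\mathbb R^*=e[\xi]$, and
$$Z[K]\cap Y=\Phi[(Z\cap\lambda)\times\mathbb R_\xi]\in S.$$
This set is closed under $F$. So $S$ is stationary in $V[K]$.

By Lemma 2 and Corollary 3, $V[K]$ and $V[G]$ have the same uB sets, and these lie in $V(\mathbb R^*)$. By (S1) and induction, $W^{V[G]}\subseteq V(\mathbb R^*)$. The two extensions agree about μ on $V(\mathbb R^*)$, so they construct the same hierarchy. ∎

## 4. Sets whose images lie in $V(\mathbb R^*)$

**Lemma 8.** In $V$, let $0<|Y|\le\omega_1$ and $S\subseteq\mathcal P_{\omega_1}(Y)$. If $j(Y),j(S)\in V(\mathbb R^*)$, then $S$ contains or is disjoint from a club.

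*Proof.* Suppose not. Let $y:\omega_1\to Y$ be onto. Then $S_0=\{\xi:y[\xi]\in S\}$ is stationary and costationary.

Take a surjection $\Phi:\lambda\times\mathbb R^*\to j(Y)$ in $V(\mathbb R^*)$. In $V[K]$ we have $|j(Y)|\le\delta$, so at most δ ordinals are needed as first coordinates. Since $|\mathbb Q|=\delta$, these ordinals are covered by a set of size at most δ in $V$. We may therefore assume $\lambda=\delta$. Put
$$B=\{\xi<\delta:\Phi[\xi\times\mathbb R_\xi]\in j(S)\}.$$
In $V[K][G]$ we have $\Phi[\xi\times\mathbb R_\xi]=j(y)[\xi]$ for club many ξ. So $B$ and $j(S_0)$ agree on a club.

The measurable cardinals of $V$ form a stationary subset of δ in $V[G]$. Replacing $S$ by its complement if necessary, assume that stationarily many of them lie outside $B$. By (S3), there is a stationary set $B_0\in V$ of measurable cardinals disjoint from $B$. Then $B_0\cap j(S_0)$ is nonstationary in $V[K][G]$. This contradicts Lemma 5(3) and properness. ∎

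**Lemma 9.** In $V$, let $A\subseteq\mathbb R$. If $j(A)\in V(\mathbb R^*)$, then $j(A)$ is uB in $V[K]$.

*Proof.* By (S1) and (T1), there are a formula φ, a set $v\in V$, a condition $a\in K$ and a function $\rho:a\to\mathbb R$ in $V$ such that $a$ forces
$$j(A)=\{x:V(\mathbb R^*)\models\varphi(x,r,v)\},\quad\text{where }r=j(\rho)(j[\cup a]).\tag{2}$$
Let γ range over the cardinals below δ with $a\in H_\gamma$. Write $H^\gamma=H^V_{(2^\gamma)^+}$, and take $\tau_\gamma$ from (S2).

Let $X\prec H^\gamma$ be countable with $\gamma,\tau_\gamma\in X$. Let $P$ be its transitive collapse, and let $\bar\gamma,\bar\tau$ be the images of $\gamma,\tau_\gamma$. Say that $X$ *accepts* a pair of reals $(x,z)$ if there is a $P$-generic $h\subseteq\mathrm{Col}(\omega,\bar\gamma)$ with $x,z\in P[h]$ and $(x,z)\in\bar\tau^h$. Define *rejects* in the same way, with $(x,z)\notin\bar\tau^h$. Both properties are $\Sigma^1_1$ in $x$, $z$ and a real coding $(X,\in,\gamma,\tau_\gamma)$.

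In $V$, call $X$ *incorrect* if $X\cap\cup a\in a$ and, for $z=\rho(X\cap\cup a)$, one of the following holds:

- $X$ accepts $(x,z)$ for some $x\notin A$;
- $X$ rejects $(x,z)$ for some $x\in A$.

The set $b$ of incorrect $X\prec H^\gamma$ is nonstationary. Otherwise $b\le a$. Take a generic containing $b$, with embedding $j':V\to M'$. Then $j'[H^\gamma]$ is incorrect in $M'$ with respect to $j'(A)$. Its transitive collapse is $H^\gamma$, and every $H^\gamma$-generic for $\mathrm{Col}(\omega,\gamma)$ is $V$-generic. This contradicts (2) and (S2) for the new generic.

So in $V$ we can choose functions $F_\gamma$ on $H^\gamma$ whose countable closure points are elementary, contain γ and $\tau_\gamma$, and are not incorrect.

Return to $V[K]$, where each $H^\gamma$ is countable. Call $X\subseteq H^\gamma$ *suitable* if it is closed under $F_\gamma$ and $\cup a\subseteq X$. For such $X$, the set $j[X]$ lies in $M$, is closed under $j(F_\gamma)$, and satisfies
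$$j[X]\cap j(\cup a)=j[\cup a]\in j(a).$$
It has the same transitive collapse as $X$, and it is not incorrect in $M$. Therefore, if a suitable $X$ accepts $(x,r)$ then $x\in j(A)$, and if it rejects $(x,r)$ then $x\notin j(A)$. Conversely, for every $x\in\mathbb R^*$ and all large $\gamma<\delta$, the suitable set $H^\gamma$ accepts or rejects $(x,r)$.

Choose a small extension $V[g]$ that contains $r$ and in which $\cup a$ is countable. In $V[g]$, let $T$ be the tree that, given $x$, searches for γ, an enumeration of a suitable $X\subseteq H^\gamma$, and a witness that $X$ accepts $(x,r)$. A fixed enumeration of $\cup a$ makes suitability a closed condition on the search. Define $T'$ in the same way for rejection.

In $V[K]$ we have $p[T]=j(A)$ and $p[T']=\mathbb R^*\setminus j(A)$. For every infinite $\eta<\delta$, the model $V[K]$ contains $V[g]$-generics through each condition of $\mathrm{Col}(\omega,\eta)$. So $(T,T')$ is an η-code in $V[g]$. Since δ is supercompact in $V[g]$, Lemma 4 applies there. ∎

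## 5. Absorbing universally Baire sets

Let $(\mathrm A_\delta)$ be the following statement: for every $a\in\mathbb Q$ and $f:a\to\Gamma^\infty$, there is a δ-code $t$ on some set $I$ such that
$$\begin{aligned}b=\{X\in\mathcal P_{\omega_1}((\cup a)\cup I):\ &X\cap\cup a\in a\text{ and }f(X\cap\cup a)=A(t,c)\\&\text{for some }c:\omega^{<\omega}\to X\cap I\}\end{aligned}\tag{3}$$
is stationary.

**Lemma 10.** If $(\mathrm A_\delta)$ holds, then $j(\Gamma^\infty)=(\Gamma^\infty)^{V[K]}$.

*Proof.* Let $A$ be uB in $V[K]$ and let $\gamma\ge\delta$. By Lemma 2 and (1), $A=A(j(t),j\circ c)$ for some γ-code $t\in V$ and some $c$. Since $j\circ c\in M$, the set $A$ belongs to $M$ and is $j(\gamma)$-uB there. As γ was arbitrary, $A\in j(\Gamma^\infty)$.

For the converse, let $a\in\mathbb Q$ and $f:a\to\Gamma^\infty$. By density, it suffices to find a condition below $a$ forcing that $j(f)(j[\cup a])$ is uB. Take $t$, $I$ and $b$ as in (3).

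There is $Z$ with $\cup a\subseteq Z\subseteq(\cup a)\cup I$ and $|Z|<\delta$ such that $b\cap\mathcal P_{\omega_1}(Z)$ is stationary. Indeed, for a sufficiently closed supercompactness embedding $i$ with critical point δ, the set $i[(\cup a)\cup I]$ has this property for $i(b)$. After renaming the elements of $Z\setminus\cup a$, the set $b\cap\mathcal P_{\omega_1}(Z)$ is a condition below $a$.

If this condition lies in $K$, then $j[Z]\in j(b)$. So for some $c:\omega^{<\omega}\to Z\cap I$ in $V[K]$,
$$j(f)(j[\cup a])=A(j(t),j\circ c)=A(t,c).$$
The second equality is (1), which applies because $|\mathbb Q|=\delta$. By Lemma 6, $c$ lies in a small extension. Pull $t$ back along $c$ and apply Lemma 4 in that extension. It follows that $A(t,c)$ is uB in $V[K]$. ∎

**Proposition 11.** Suppose $(\mathrm A_\delta)$ holds in $V$ and in every $\mathrm{Col}(\omega_1,\eta)$-extension of $V$ with $\eta<\delta$. Then $W$ is measured and $\mathcal P(\mathbb R)\cap W=\Gamma^\infty$. Moreover, for uB sets $\vec A$,
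$$\mathbf W\models\varphi(\vec A)\iff\ \Vdash_{\mathrm{Col}(\omega,<\delta)}\text{“}\mathbf W\models\varphi(\vec A^{\dot G})\text{”}.\tag{4}$$

*Proof.* Suppose $W$ is not measured. Let α be least such that $W_\alpha$ is not measured, and let $Y,S\in W_\alpha$ witness this. The existence of such a level is $\Sigma_2$ in the parameter $\Gamma^\infty$, and $V_\delta\prec_{\Sigma_2}V$. So $\alpha<\delta$ and $|W_\alpha|<\delta$.

Force with $\mathrm{Col}(\omega_1,|W_\alpha|)$. This adds no ω-sequences, preserves stationarity, and preserves $\Gamma^\infty$ by Corollary 3. Hence it does not change $\mathbf W$ or its levels. We may therefore assume that $|Y|\le\omega_1$, with $(\mathrm A_\delta)$ still true.

By Lemma 10, $M$ and $V[K]$ have the same uB sets. In $M$, all levels below $j(\alpha)$ are measured. Lemmas 1 and 7 give
$$j(W_\alpha)=W_{j(\alpha)}^{V[K]}\subseteq V(\mathbb R^*).$$
Lemma 8 now contradicts the choice of $Y$ and $S$.

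So $W$ is measured. Working again over the original $V$, Lemmas 10, 1 and 7 give
$$\mathbf W^M=\mathbf W^{V[K]}=\mathbf W^{V[G]}.$$
If $A\in\mathcal P(\mathbb R)\cap W$, then $j(A)\in V(\mathbb R^*)$. By Lemmas 9 and 10, $j(A)\in j(\Gamma^\infty)$, and so $A\in\Gamma^\infty$.

Finally, for uB sets $A$ we have $j(A)=A^K=A^G$, by the sentence following (1). Elementarity of $j$ and homogeneity of the collapse give (4). ∎

## 6. Proof of the theorem

Now let κ be supercompact, and assume a proper class of Woodin cardinals.

**Lemma 12.** Let $h\subseteq\mathbb P$ be generic, with $(2^\kappa)^V$ countable in $V[h]$. Let λ be sufficiently large. Let $k:V\to N$ have critical point κ, with $\delta=k(\kappa)>\lambda$ and $N^\lambda\subseteq N$. Then $N[h]$ and $V[h]$ have the same ω-sequences of ordinals and the same uB sets, and the hypotheses of Proposition 11 hold in $N[h]$ at δ.

*Proof.* Choose a cardinal $\gamma\ge\kappa+|\mathbb P|$ such that every γ-uB set of $V[h]$ is uB. Let $t$ be a γ-code on a set $I$, as in Lemma 2. Choose a regular $\theta>2^\gamma$ with $\mathbb P,t,I\in H_\theta$, and suppose $\lambda\ge|H_\theta|$.

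Then $N[h]$ is closed under λ-sequences in $V[h]$. In $N[h]$, the cardinal δ is supercompact and there is a proper class of Woodin cardinals.

Every uB set of $N[h]$ is γ-uB in $V[h]$, and hence uB there. Conversely, by Lemma 2 and (1), every uB set of $V[h]$ has the form
$$A(k(t),k\circ c),\qquad c:\omega^{<\omega}\to I.\tag{5}$$
Here $k\circ c\in N[h]$, and $k(t)$ is a δ-code in $N[h]$. By Lemma 4, the set is uB in $N[h]$.

It remains to verify $(\mathrm A_\delta)$ in $N'=N[g]$. Here either $g=h$, or $g$ is $h$ followed by a generic for $\mathrm{Col}(\omega_1,\eta)$ with $\eta<\delta$. This collapse is the same poset in $N[h]$ and $V[h]$, so it suffices to consider generics over $V[h]$. In both cases $g$ is generic for some $\mathbb P'\in k(V_\kappa)$. In $N'$, the pair $k(t)$ is still a δ-code, and by Corollary 3 every uB set still has the form (5).

Work in $V[g]$. For $\Sigma\subseteq k(V_\kappa)$ closed under pairs and containing $\mathbb P'$, put
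$$\mathcal H(\Sigma)=\{k(u)(y):u\in V,\ u:V_\kappa\to H_\theta,\ y\in\Sigma\}.$$
The Tarski–Vaught test gives $\mathcal H(\Sigma)\prec k(H_\theta)$. Hence $\mathcal H(\Sigma)[g]\prec H_{k(\theta)}^{N'}$. Also $\Sigma\cup k[H_\theta]\subseteq\mathcal H(\Sigma)$.

Fix $a$ and $f$ in $N'$ as in $(\mathrm A_\delta)$. Define $b$ by (3), using the code $k(t)$ on $k(I)$, and suppose that $b$ is nonstationary in $N'$. Both $a$ and $f$ have names in $k(V_\kappa)$. By elementarity of $\mathcal H(k(V_\kappa))[g]$, some function of the form
$$F=(k(u_0)(y_0))^g,\qquad y_0\in k(V_\kappa),$$
witnesses that $b$ is nonstationary.

The set $\{k(u):u\in V,\ u:V_\kappa\to V_\kappa\}$ is a countable element of $N'$, because $(2^\kappa)^V$ has been collapsed. In $N'$, choose a countable $X\prec H_{k(\theta)}^{N'}$ that includes this set, contains $y_0,\mathbb P',g,k(V_\kappa)$, and satisfies $X\cap\cup a\in a$. Put $\Sigma=X\cap k(V_\kappa)$.

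If $y\in\Sigma$ and $k(u)(y)\in k(V_\kappa)$, we may take $u$ to map into $V_\kappa$, and then $k(u)\in X$. Therefore
$$\mathcal H(\Sigma)\cap k(V_\kappa)=\Sigma.$$
For every $\mathbb P'$-name in $N$, there is a name in $k(V_\kappa)$ forced to equal it whenever its value has rank below δ. By elementarity, it follows that
$$\mathcal H(\Sigma)[g]\cap V_\delta^{N'}=\{\tau^g:\tau\in\Sigma\text{ is a name}\}=X\cap V_\delta^{N'}.\tag{6}$$

By (5), write $f(X\cap\cup a)=A(k(t),k\circ c)$. In $N'$, let $X'$ be the closure of $(X\cap\cup a)\cup\mathrm{ran}(k\circ c)$ under $F$. The function $F$ and all these generators belong to $\mathcal H(\Sigma)[g]$. So $X'\subseteq\mathcal H(\Sigma)[g]$, and (6) gives $X'\cap\cup a=X\cap\cup a$. Thus $X'$ is a closure point of $F$ lying in $b$, a contradiction. ∎

*Proof of the Theorem.* Suppose first that $(2^\kappa)^V$ is countable in $V[h]$. Take $k:V\to N$ and δ as in Lemma 12. By Proposition 11, clauses (a) and (b) hold in $N[h]$. By Lemma 1, $\mathbf W^{N[h]}=\mathbf W^{V[h]}$. Both clauses are first-order statements about $\mathbf W$, so they hold in $V[h]$.

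For (d), choose one $k$ that works for both $V[h]$ and $V[h][h']$. Let $N^*$ be a $\mathrm{Col}(\omega,{<}\delta)$-extension of $N[h][h']$. Since the Lévy collapse absorbs small forcing, $N^*$ is also a $\mathrm{Col}(\omega,{<}\delta)$-extension of $N[h]$. The tuples $\vec A$ and $\vec A^{h'}$ have the same canonical extension $\vec A^*$ to $N^*$. Applying (4) in $N[h]$ and in $N[h][h']$, we obtain
$$\mathbf W^{V[h]}\models\varphi(\vec A)\iff\mathbf W^{N^*}\models\varphi(\vec A^*)\iff\mathbf W^{V[h][h']}\models\varphi(\vec A^{h'}).$$

The model $N^*$ is also a $\mathrm{Col}(\omega,{<}\delta)$-extension of $N$. By homogeneity and the elementarity of $k$, every sentence φ therefore satisfies
$$\mathbf W^{V[h]}\models\varphi\iff V\models\text{“}\mathrm{Col}(\omega,{<}\kappa)\text{ forces }\mathbf W\models\varphi\text{”}.$$
This proves (c). It also transfers (a) and (b) to every $\mathrm{Col}(\omega,{<}\kappa)$-extension of $V$. ∎
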